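\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\Sp{\mathbb S^2}
\newcommand\db{\bar\partial}
\newcommand\rt{\tilde r}
\newcommand\EE{\mathcal E}
\newcommand\GG{\mathcal G}
\newcommand\KK{\mathcal K}
\newcommand\BB{\mathcal B}
\newcommand\dd{\,\mathrm d}

\title[Bubble towers for Schr\"odinger maps]{Finite time bubble towers for two dimensional Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
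A two dimensional Schr\"odinger map can lose regularity by concentrating a harmonic map. We prove that arbitrarily many harmonic maps can concentrate at the same point in finite time. For every $m$ we construct a solution, with data in all Sobolev spaces, that forms a tower of $m$ concentric bubbles of degree one, and we compute all $m$ rates. The singular points, the height and orientation of each tower, and the limiting map outside small discs can be prescribed. In particular, in every degree $d\ne0$ the whole degree can collapse into one point at an energy arbitrarily close to the minimum $4\pi|d|$. The towers are not equivariant: each new bubble is driven by the interaction of the two preceding scales. The proof combines a formal solution of infinite order, built in homogeneous coordinates, with an energy estimate whose growth is governed by the Hopf differential alone.
\end{abstract}

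\maketitle
\tableofcontents

\section{Introduction}

We study the Schr\"odinger map equation
\begin{equation}\label{SM}
\partial_t\phi=\phi\times\Delta\phi,\qquad \phi(t):\RR^2\to\Sp\subset\RR^3,
\end{equation}
which is the Landau--Lifshitz equation of an isotropic ferromagnet without damping. Smooth solutions conserve the energy and the degree,
\[
E(\phi)=\frac12\int|\nabla\phi|^2\dd x,\qquad \deg\phi=\frac1{4\pi}\int\phi\cdot(\partial_1\phi\times\partial_2\phi)\dd x,
\]
and both are invariant under the scaling $\phi(\lambda^2t,\lambda x)$. One has $E\ge4\pi|\deg|$, with equality for the rational functions of $z=x_1+ix_2$ or of $\bar z$. These are the harmonic maps.

A small localized spin excitation disperses. Li, Sun, and Zhao \cite{LSZ} recently determined its rate of decay and its waveform. A large excitation may instead focus, and the corresponding problem is to describe its shape at the singular time. The soliton resolution conjecture predicts a limiting map plus finitely many harmonic maps, or \emph{bubbles}, concentrating at separated scales. It does not say which configurations occur. The first question is whether a singular point can carry more than one bubble. In this paper we show that it can carry any number.

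\subsection{Historical background}

Local well-posedness for smooth data is proved in \cite{SSB,DW,McG}. Solutions of small energy are global \cite{BIKT1}, and $1$-equivariant solutions with energy below $4\pi$ are global and scatter \cite{BIKT2}. Without symmetry there are solitary waves below $4\pi$ \cite{W,CH}. Near the harmonic map $z^k$, the $k$-equivariant solutions are global for $k\ge3$ \cite{GKT,GNT} and for $k=2$ \cite{BPT}.

Finite time blowup was discovered by Merle, Rapha\"el, and Rodnianski \cite{MRR}, and by Perelman \cite{P} with a continuum of rates. Jendrej, Xu, Yuan, and Zhao \cite{JXYZ} obtained the quantized rates $t^L|\log t|^{-2L/(2L-1)}$, known for the heat flow from \cite{BHK,RS}. All these solutions are $1$-equivariant and have one bubble. With damping, blowup at several points with one bubble at each was constructed without symmetry by D\'avila, del Pino, and Wei \cite{DPW} and by Wei, Zhang, and Zhou \cite{WZZ}.

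Several bubbles at one point have been found in two related settings. For $2$-equivariant wave maps, Jendrej and Krieger \cite{JK} constructed two concentric bubbles collapsing in finite time, and Krieger and Palacios \cite{KP} any number. For Schr\"odinger maps, Yin \cite{Y} constructed $k$-equivariant towers, $k\ge3$, which concentrate in \emph{infinite} time. He expects finite time analogues of \cite{JK,KP} to exist, but not in the $1$-equivariant class, where towers are excluded for the heat flow \cite{Ho,K}. To our knowledge, no finite time singularity of \eqref{SM} with more than one bubble has appeared in the literature.

\subsection{Main results}

Fix an integer $n\ge2$, and for $j\ge0$ put
\begin{equation}\label{rates}
\gamma_j=\frac{2nj}{2n-1}+\frac{j(j-1)}2,\qquad \lambda_j(t)=\frac{t^{nj}}{|\log t|^{\gamma_j}},\qquad c_j=\frac{(-2n)^{-j(j-1)/2}}{j!}.
\end{equation}
Let $\BB_j$ be the harmonic map of degree one whose stereographic coordinate is $c_j/z$ for odd $j$ and $z/c_j$ for even $j$. Since \eqref{SM} is invariant under $\phi(t)\mapsto-\phi(T-t)$, we place the singular time at $t=0$.

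\begin{theorem}\label{main}
Let $Q\in\Sp$ and let $\phi_*:\RR^2\to\Sp$ satisfy $\phi_*-Q\in H^\infty$. Let $x_1,\dots,x_I\in\RR^2$ be distinct points, $m_1,\dots,m_I$ nonzero integers, and $\epsilon>0$. There exist $T>0$ and a solution of \eqref{SM} with $\phi-Q\in C((0,T];H^\infty)$ and the following properties.
\begin{enumerate}
\item \emph{Limiting map.} The solution extends smoothly to $[0,T]\times\RR^2$ minus the points $(0,x_i)$. The map $\phi_0=\phi(0)$ equals $\phi_*$ outside the discs $B(x_i,\epsilon)$, and $\|\phi_0-\phi_*\|_{H^1}<\epsilon$.
\item \emph{Bubble towers.} Let $z_i=x-x_i\in\CC$ if $m_i>0$, and $z_i=\overline{x-x_i}$ if $m_i<0$. There are $O_i\in SO(3)$ such that
\begin{equation}\label{tower}
\lim_{t\downarrow0}\Big\|\nabla\Big(\phi(t)-\phi_0-\sum_{i=1}^I\sum_{j=1}^{|m_i|}O_i\BB_j\Big(\frac{z_i}{\lambda_j(t)}\Big)\Big)\Big\|_{L^2}=0.
\end{equation}
\item \emph{Rate, energy, and degree.} On a small disc around $x_i$, one has $\sup|\nabla\phi(t)|\simeq\lambda_{|m_i|}(t)^{-1}$ as $t\downarrow0$. Moreover,
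\[
E(\phi)=E(\phi_0)+4\pi\sum_i|m_i|,\qquad \deg\phi=\deg\phi_*+\sum_im_i.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every integer $d\neq0$ and every $\epsilon>0$, there are initial data in $Q+H^\infty$, of degree $d$ and energy less than $4\pi|d|+\epsilon$, whose solution blows up in finite positive time at a single point. The energy concentrating at this point is exactly $4\pi|d|$, and it is carried by $|d|$ bubbles.
\end{corollary}

\begin{remark}[Absence of symmetry]
All bubbles at one point have the same orientation, whereas consecutive bubbles in the equivariant towers of \cite{JK,KP,Y} have opposite degrees. Our local model is only symmetric under $x\mapsto-x$. The force that drives the inner bubbles, computed in Lemma~\ref{force}, vanishes for equivariant maps. Corollary~\ref{cor} also contrasts with the equivariant global regularity results \cite{GKT,GNT,BPT}, which hold at the same energies.
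\end{remark}

\begin{remark}[The rates]
The outer scale $\lambda_1$ is the quantized rate of \cite{JXYZ}. The other scales are determined by it, and the exponents $\gamma_j$ with $j\ge2$ do not occur for the single bubbles of \cite{MRR,P,JXYZ}. We make no claim about the stability of the towers or about their being the only ones.
\end{remark}

\subsection{Outline of the proof}

We construct a tower of height $m$ at the origin that solves \eqref{SM} up to an error vanishing to infinite order, and then correct it to an exact solution.

\smallskip\noindent\underline{\textit{1. Homogeneous coordinates.}}
We write the map as the quotient of the components of $U\in\CC^2$. A tower is then a pair of polynomials with $m$ complex parameters $a_j$, where $|a_j|\simeq\lambda_j$. The tension field is, up to a quadratic term, the $\partial$ derivative of a single quantity $f(U)$. This is a form of the Bogomolny factorization. It reduces the elliptic problem on the whole tower to two Cauchy transforms, which lose only logarithms.

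\smallskip\noindent\underline{\textit{2. Improvement of the error.}}
We solve a free Schr\"odinger equation away from the core, choose the $a_j$ so that $m$ moments of the error vanish, and solve the elliptic problem in the core. Each round gains a fixed power of $t$. Alternating inner and outer corrections goes back to \cite{KST,P}, and a nonlocal equation for the outer scale appears in \cite{BHK,DPW}. Summing all rounds in symbol classes is familiar from gluing constructions such as \cite{Hi}.

\smallskip\noindent\underline{\textit{3. Adding a bubble.}}
As in \cite{KP}, we proceed by induction on the height. A tiny bubble at the center of a tower is driven by the value of $f$ there. We compute this value, and obtain at leading order
\begin{equation}\label{law}
2\log\Big|\frac{a_j}{a_{j+1}}\Big|\;\dot a_{j+1}=-\frac{\bar a_j}{\bar a_{j-1}}\,\dot a_j,\qquad a_0=1.
\end{equation}
Thus the collapse of one bubble makes the next collapse at the same time. The constants \eqref{rates} solve \eqref{law}.

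\smallskip\noindent\underline{\textit{4. The exact solution.}}
In the linearized equation, the only term that changes the $L^2$ norm is the Hopf differential. On the tower it is $O(1/t)$, although $|\nabla\phi|^2\simeq\lambda_m^{-2}$ at the center. Perturbations therefore grow polynomially, and a compactness argument in the manner of \cite{Me} removes the error. No coercivity estimate is needed.

\subsection{Organization of the paper}

Section~\ref{s2} introduces the coordinates and states the main iteration proposition. Section~\ref{s3} treats the radiation field, and Section~\ref{s4} proves the proposition. Section~\ref{s5} constructs formal towers of every height. The main results are proved in Section~\ref{s6}, using the energy estimate of Appendix~\ref{app}.

\subsection{Notation}

We write $r=|z|$, $\partial=\partial_z$, $\db=\partial_{\bar z}$, $H^\infty=\bigcap_sH^s$, and
\[
\sigma=\log(1/t),\qquad \rho=(t+r^2)^{1/2},\qquad R=t^{3/4},\qquad \ell_j=t^{nj}.
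\]
A dot is a time derivative. We fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(r/R)$ and $\chi_*=\chi(r/\sqrt t)$. Constants may depend on $n$ and on the height $m\geq1$.

\section{Homogeneous formulation and the iteration scheme}\label{s2}

\subsection{Homogeneous coordinates}

For $U=(U^1,U^2)\in\CC^2\setminus\{0\}$, let $[U]$ be the point $u\in\Sp$ with $(u_1+iu_2)/(1+u_3)=U^1/U^2$. Put $U\wedge V=U^2V^1-U^1V^2$ and $\langle V,U\rangle=V^1\bar U^1+V^2\bar U^2$, and define
\begin{gather*}
N(U)=U\wedge(i\partial_t+\Delta)U-\frac{4}{|U|^2}\big(\langle\partial U,U\rangle\,U\wedge\db U+\langle\db U,U\rangle\,U\wedge\partial U\big),\\
f(U)=\frac{U\wedge\db U}{|U|^4},\qquad \Theta(U)=\frac{U\wedge\partial_tU}{|U|^4}.
\end{gather*}
If $U$ is multiplied by a nonvanishing function $g$, then $N$ is multiplied by $g^2$, while $f$ and $\Theta$ are multiplied by $\bar g^{-2}$. Also,
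\[
N((w,1))=(i\partial_t+\Delta)w-\frac{2\bar w}{1+|w|^2}\sum_{l=1}^2(\partial_lw)^2,
\]
which is the stereographic form of \eqref{SM}. Hence, for $u=[U]$, the defect $\partial_tu-u\times\Delta u$ is the real part of $N(U)$ times a smooth homogeneous function of $U$.

Using $|U|^2\partial U\wedge\db U=\langle\partial U,U\rangle U\wedge\db U-\langle\db U,U\rangle U\wedge\partial U$, we obtain the basic identity
\begin{equation}\label{id}
\frac{N(U)}{|U|^4}=i\Theta(U)+4\partial f(U)+8f(U)\frac{\langle U,\db U\rangle}{|U|^2}.
\end{equation}
The gradient and the Hopf differential $\partial u\cdot\partial u$ satisfy
\begin{equation}\label{hopfid}
|\nabla u|\simeq\frac{|U\wedge\partial U|+|U\wedge\db U|}{|U|^2},\qquad |\partial u\cdot\partial u|=4|U\wedge\partial U|\,|f(U)|.
\end{equation}

\subsection{Holomorphic towers}

Let $e_j=(1,0)$ for even $j$ and $e_j=(0,1)$ for odd $j$, and let $\iota_j=e_j\wedge e_{j+1}=(-1)^{j+1}$. For $a=(a_1,\dots,a_m)$, put $a_0=p_0=1$, $p_{j+1}=a_jp_j$, $\mu_j=|a_j|$, and
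\[
H_a=\sum_{j=0}^{m+1}h_j,\qquad h_j=p_jz^{m+1-j}e_j.
\]
We always assume $0<\mu_j\ll\mu_{j-1}$ and $\mu_1\ll R$. With $\Lambda_a=\prod_{i=0}^m(r+\mu_i)$, we have
\begin{equation}\label{mono}
|h_j|=\Lambda_a\prod_{i<j}\frac{\mu_i}{r+\mu_i}\prod_{i\ge j}\frac r{r+\mu_i},\qquad |H_a|\simeq\Lambda_a.
\end{equation}
The second relation holds because the largest $h_j$ dominates all other terms with the same direction.

Let $H_{>j}=\sum_{i>j}h_i$ and $H_{\le j}=H_a-H_{>j}$. Then $a_j\partial_{a_j}H_a=H_{>j}$ and $z\partial H_a=(m+1)H_a-\sum_{j=0}^mH_{>j}$. Since $H_a\wedge H_{>j}=H_{\le j}\wedge H_{>j}$, \eqref{mono} gives
\begin{equation}\label{D}
\frac{|H_a\wedge\partial H_a|}{|H_a|^2}\lesssim D:=\sum_{j=0}^m\frac{\mu_j}{(r+\mu_j)^2}.
\end{equation}
For $1\le k\le m$ we write $k'=2(m-k)+1$. Along a path $a(t)$, we set
\[
\GG_k(a)=\int\chi_R\,\bar z^{k'}\Theta(H_a)\dd x=\sum_{j=1}^m\GG_{kj}(a)\dot a_j .
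\]

\begin{lemma}\label{gram}
Let $L_1=\log(R/\mu_1)$ and $L_k=\log(\mu_{k-1}/\mu_k)$ for $k\ge2$. Uniformly in $a$ and $t$,
\begin{equation}\label{gram1}
\bar p_k^2\GG_{kj}=2\pi\iota_kL_k\delta_{jk}+O(1),\qquad |p_k|^2|\nabla_a\GG_{kj}|\lesssim\mu_j^{-1}.
\end{equation}
Further derivatives $t\partial_t$ and $\mu_i\nabla_{a_i}$ of $\GG_{kj}$ and $\nabla_a\GG_{kj}$ obey the same upper bounds, up to a factor $|\log\mu_m|$.
\end{lemma}

\begin{proof}
The integrand of $\bar p_k^2\GG_{kj}$ is $\chi_RZ_kY_j$, where
\[
Z_k=\frac{\bar p_k^2\bar z^{k'}}{|H_a|^2},\qquad Y_j=\frac{H_{\le j}\wedge H_{>j}}{a_j|H_a|^2}.
\]
Since $|Z_k|=|h_k||h_{k+1}|/(\mu_k|H_a|^2)$, \eqref{mono} gives
\[
|Z_j|+|Y_j|\lesssim\frac r{(r+\mu_j)^2}\,\frac{\mu_{j-1}}{r+\mu_{j-1}}.
\]
So the integral is $O(1)$, except for the contribution of $\mu_k<r<\min(\mu_{k-1},R)$ when $j=k$. There $h_k$ and $h_k\wedge h_{k+1}$ are the leading terms, and
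\[
Z_kY_k=\iota_kr^{-2}\big(1+O(\mu_k/r+r/\mu_{k-1})\big).
\]
This proves the first estimate.

Differentiation in $a_i$ annihilates $h_l$ or replaces the factor $\mu_i/(r+\mu_i)$ in \eqref{mono} by $1/(r+\mu_i)\le1/r$. Moreover, $H_{>j}/a_j$ is independent of $a_j$. Hence $|p_k|^2|\nabla_a\GG_{kj}|\lesssim\int_0^\infty(r+\mu_j)^{-2}\dd r=\mu_j^{-1}$. The derivatives $t\partial_t$ and $\mu_i\nabla_{a_i}$ preserve the pointwise majorants just used.
\end{proof}

\subsection{Admissible maps}

Until Section~\ref{s6}, functions are germs at $(t,z)=(0,0)$ in $\{t\ge0\}$. They are smooth away from that point, including up to $t=0$. Put
\[
\rt=r+\ell_m,\qquad \Lambda=\prod_{j=1}^m(r+\ell_j),\qquad \nu=\min(\rt,\rho^{2n}).
\]
We write $F\prec M$ if $|F|\le C_\varepsilon\rho^{-\varepsilon}M$ for every $\varepsilon>0$. We write $F\in S(M)$ if
\[
\partial_t^k\partial_x^\beta F\prec\rho^{-2k}\rt^{-|\beta|}M\qquad\text{for all }k,\beta.
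\]
For functions of $t>0$ alone, $\rho$ is replaced by $\sqrt t$. A function is \emph{flat} if all its derivatives are $O(\rho^l)$ for every $l$. We use two standard facts.
\begin{itemize}
\item[(S1)] If $F\in S(M)$, $F\prec M'$, and $M\le\rho^{-C}M'$, then $F\in S(M')$. To see this, interpolate between $F$ and its derivatives of very high order on boxes of size $\rho^2\times\rt$, where all our weights are comparable to constants.
\item[(S2)] If $W_i\in S(\rho^{\alpha_i}M)$ and $\alpha_i\uparrow\infty$, then $W=\sum_i\chi(\rho/\varepsilon_i)W_i$ satisfies $W-\sum_{i<l}W_i\in S(\rho^{\alpha_l}M)$ for all $l$, provided $\varepsilon_i\to0$ fast enough.
\end{itemize}

\begin{definition}\label{adm}
A function $U$ is \emph{admissible of height $m$} if $U^1$ and $U^2$ have the parities of $z^{m+1}$ and $z^m$, and
\[
U=z^{m+1}e_0+z^me_1+\chi_*\sum_{j=2}^{m+1}h_j+V,
\]
where $a_j\in S(t^{nj})$ and
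\begin{gather}
a_j=c_j\lambda_j\big(1+O(\sigma^{-1/2})\big),\qquad t\dot a_j=njc_j\lambda_j\big(1+O(\sigma^{-1/2})\big),\label{A1}\\
V\in S\big(\Lambda(r+\ell_1)\rho^{2n-2}\big),\qquad \db V\in S(\Lambda\nu\rho^{-2}).\label{A2}
\end{gather}
It is a \emph{formal tower} if, in addition, $N(U)$ is flat.
\end{definition}

An admissible $U$ equals $H_a+V$ for $r\le\sqrt t$. By \eqref{mono}, it satisfies
\begin{equation}\label{basic}
\begin{gathered}
U\in S(\Lambda),\qquad |U|^{-1}\in S(\Lambda^{-1}),\qquad \db U\in S(\Lambda\nu\rho^{-2}),\\
z^{-m}U-e_1\in S(\rho)\quad\text{in }r\ge R/4.
\end{gathered}
\end{equation}
We measure errors in the classes
\[
\EE_\alpha=S(\Lambda^2\rho^{2\alpha-2}\rt^{-1}).
\]

\begin{lemma}\label{pert}
Let $\alpha\ge nm$ and $\delta=\rho^{2\alpha}$. Suppose that, in some region, $U$ and $U+W$ satisfy \eqref{basic}, $W\in S(\Lambda\delta\rt^{-1})$, and $\db W\in S(\Lambda\delta\rho^{-2})$. Then the following hold in that region.
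\begin{enumerate}
\item $N(U+W)-N(U)\in\EE_\alpha$.
\item For $r\ge R/4$, with $w=z^{-m}W^1$,
\begin{align*}
N(U+W)-N(U)-z^{2m}(i\partial_t+\Delta)w&\in\EE_{\alpha+1/2},\\
f(U+W)-f(U)-\bar z^{-2m}\db w&\in S(r^{-2m}\delta\rho^{-1}).
\end{align*}
\item If $W$ is supported in $r\le2\sqrt t$ and $W\in S(\Lambda M)$ with $M=t^{\alpha-1}\min(\rt,R)$, then
\[
N(U+W)-N(U)-4|U|^4\partial\big(|U|^{-4}U\wedge\db W\big)\in\EE_{\alpha+1/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each term of $N$ contains $\partial_tU$, or $\partial\db U$, or a product $\partial U\,\db U$. Expanding the difference and using $\nu\le\rt$ gives (i).

For (ii), divide $U$ and $W$ by $z^m$. Then $U-e_1\in S(\rho)$, $\db U\in S(\rho^{2n-2})$, $W\in S(\delta/r)$, and $\rho^{2n}/r\lesssim\rho$. So every term of the two differences other than $e_1\wedge(i\partial_t+\Delta)W$ and $e_1\wedge\db W$ gains a factor $\rho$.

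For (iii), we have $f(U+W)-f(U)-|U|^{-4}U\wedge\db W\in S(\Lambda^{-2}M\rt/t)$. By \eqref{id}, the expression in (iii) belongs to $S(\Lambda^2t^{-1}(M+t^{\alpha-1}\nu))$. Finally, $\rt(\min(\rt,R)+\nu)/t\lesssim t^{1/4}$ for $r\le2\sqrt t$.
\end{proof}

\subsection{The main iteration proposition}

For $1\le k\le m$, define the moments
\[
\Pi_k(U)=\bar p_k^2\int\chi_R\,\bar z^{k'}\frac{N(U)}{|U|^4}\dd x.
\]
Since $|p_k|^2r^{k'}\prec\Lambda^2/\rt$, an error $N(U)\in\EE_\alpha$ has $\Pi_k\in S(t^{\alpha-1})$. By \eqref{id},
\begin{equation}\label{Pi}
\Pi_k(U)=\bar p_k^2\int\bar z^{k'}\Big(i\chi_R\Theta(U)+8\chi_Rf(U)\frac{\langle U,\db U\rangle}{|U|^2}-4f(U)\,\partial\chi_R\Big)\dd x.
\end{equation}

\begin{proposition}[Improvement of the error]\label{iter}
Let $\alpha\ge nm$ and $q\ge2$, with $q\ge\gamma_m+\frac12$ if $\alpha=nm$. Let $U$ be admissible, and suppose that
\begin{equation}\label{hyp}
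N(U)\in\EE_\alpha,\qquad N(U)\in\EE_{\alpha+1/4}\ \text{ in }r\ge R/2,\qquad |\Pi_k(U)|\lesssim t^{\alpha-1}\sigma^{1-q}.
\end{equation}
Then there is an admissible $U'$ with $N(U')\in\EE_{\alpha+1/4}$, $a'-a\in S(t^\alpha)$, and $V'-V\in S(\Lambda\rho^{2\alpha-2}\rt)$.
\end{proposition}

The proof is given in Section~\ref{s4}. Note that adding to $V$ any function in $S(\Lambda\rho^{2\alpha-2}\rt)$, with $\alpha\ge nm$, preserves \eqref{A2}.

\section{Estimates for the radiation field}\label{s3}

\subsection{The free equation}

\begin{lemma}\label{free}
Let $\alpha\ge2$. Let $G\in S(\rho^{2\alpha-2}\rt^{-1})$ be odd in $z$ and supported near the origin. Then
\[
F^\sharp(t)=i\int_t^\infty e^{i(t-s)\Delta}G(s)\dd s
\]
is the sum of a polynomial solution of the free Schr\"odinger equation and an odd $F\in S(\rho^{2\alpha-2}\rt)$. In particular, $(i\partial_t+\Delta)F=G$.
\end{lemma}

\begin{proof}
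Split $G$ into pieces $G_\tau$ supported in $\tau/2\le\rho\le2\tau$, with $\tau$ dyadic, and let $F_\tau$ be the corresponding solutions. Rescale parabolically to $\tau=1$ and divide $F_\tau$ by $\tau^{2\alpha-1-\varepsilon}$. Then
\[
|\partial_t^k\partial_x^\beta G_\tau|\lesssim(r+\varrho_0)^{-1-|\beta|},\qquad \varrho_0=\tau^{2nm-1}.
\]
Split $G_\tau$ again into odd pieces $g$ supported in $r\simeq\varrho$, for dyadic $\varrho\in(\varrho_0,1]$, and in $r\lesssim\varrho=\varrho_0$. By oddness, for every $l$,
\[
|\partial_t^k\partial_\xi^\beta\hat g|\lesssim\varrho^2\langle\xi\rangle^{1-|\beta|}\langle\varrho\xi\rangle^{-l}.
\]
The solution with source $g$ has Fourier transform $i\int_0^\infty e^{is|\xi|^2}\hat g(t+s,\xi)\dd s$. Integration by parts in $s$ shows that it obeys the same bounds with an additional factor $\langle\xi\rangle^{-2}$. The derivatives $\partial_t^k\partial_x^\beta$ of this solution are therefore $O(\varrho^2(r+\varrho)^{-1-|\beta|}\langle r\rangle^{-l})$. Summing in $\varrho$,
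\begin{equation}\label{piece}
|\partial_t^k\partial_x^\beta F_\tau|\lesssim|\log\tau|\,(r+\varrho_0)^{1-|\beta|}\langle r\rangle^{-l},\qquad|\beta|\ge1.
\end{equation}
The pieces with $\varrho\ll1$ vanish for $t\le c$. For $t\le c/2$, repeated integration by parts thus produces no boundary terms, and $F_\tau$ is uniformly Schwartz there. Also, $F_\tau=0$ for $t\ge4$.

Now undo the scaling. Let $d$ be the odd integer with $d<2\alpha-1\le d+2$. Let $P_\tau$ be the Taylor polynomial of $F_\tau$ at the origin of parabolic degree $d$, where $t$ has degree two. It is odd, and it solves the free equation because $G_\tau$ vanishes near the origin. Its coefficients of degree $j$ are $O(\tau^{2\alpha-1-j-\varepsilon})$, so $\sum P_\tau$ converges.

Put $F=\sum(F_\tau-P_\tau)$, and fix a point. The $O(|\log\rho|)$ terms with $\tau\gg\rho$ are bounded by Taylor's formula, and those with $\tau\simeq\rho$ by \eqref{piece}. For $\tau\ll\rho$, the function $F_\tau$ either vanishes or decays rapidly in $r/\tau$, and the $P_\tau$ sum geometrically. This gives the required bounds for $|\beta|\ge1$. The case $\beta=0$ follows by oddness.
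\end{proof}

\begin{corollary}\label{outer}
Let $U$ be admissible, with $N(U)\in\EE_\alpha$ and $\alpha\ge nm$. After adding to $V$ a function in $S(\Lambda\rho^{2\alpha-2}\rt)$, we still have $N(U)\in\EE_\alpha$, and $N(U)\in\EE_{\alpha+1/2}$ in $r\ge R/2$.
\end{corollary}

\begin{proof}
The function $N(U)$ is odd. Apply Lemma~\ref{free} to $-(1-\chi(4r/R))z^{-2m}N(U)$, cut off near the origin. Add $z^mFe_0$ to $U$, and use Lemma~\ref{pert}(i),(ii).
\end{proof}

\subsection{The field of the outer bubble}

Let $\Psi=(1-\chi(4r/R))/z$. Then $\db\Psi=R^{-2}g(z/R)$, where $g\in C_c^\infty$ is radial and $\hat g(0)=\int g=\pi$. Fourier inversion gives
\[
\big(e^{i(t-s)\Delta}\db\Psi(s)\big)(0)=\tfrac i4\kappa(t,s),\qquad \kappa(t,s)=\frac1{R(s)^2}\,\kappa_0\Big(\frac{s-t}{R(s)^2}\Big),
\]
with $\kappa_0(y)=\frac1{i\pi}\int_0^\infty e^{iyv}\hat g(\sqrt v)\dd v$. The function $\kappa_0$ is smooth on $[0,\infty)$. As $y\to\infty$ it has the expansion $1/y+O(y^{-2})$, which may be differentiated.

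Given $\alpha\ge2$, $q>1$, and a small $T>0$, put $\theta(t)=\chi(4t/T)$ and define
\begin{gather*}
\|v\|=\sup_{0<t\le T}t^{1-\alpha}\sigma^q|v(t)|,\\
\KK v(t)=\int_0^T\Big(1_{s>t}\,\kappa(t,s)-\sum_{0\le j\le\alpha-1}\frac{t^j}{j!}\partial_t^j\kappa(0,s)\Big)\theta(s)v(s)\dd s.
\end{gather*}

\begin{lemma}\label{K}
With $C$ independent of small $T$,
\begin{equation}\label{K1}
|\KK v(t)|\le\Big(\frac\sigma2+\frac\sigma{q-1}+C\Big)t^{\alpha-1}\sigma^{-q}\|v\|.
\end{equation}
If $\alpha=n$ and $v=t^{n-1}\sigma^{-\gamma_1}$, then, as $t\to0$,
\begin{equation}\label{K2}
\KK v=-\big((2n-\tfrac32)\sigma+O(1)\big)v.
\end{equation}
Let $\KK_0v(t)=\int_t^T\kappa(t,s)\chi(s/t)\theta(s)v(s)\dd s$. If $\|v\|<\infty$, then $(\KK-\KK_0)v\in S(t^{\alpha-1})$. If, moreover, $v$ is smooth and $(t\partial_t)^iv\prec t^{\alpha-1}$ for $i<j$, then
\begin{equation}\label{K3}
(t\partial_t)^j\KK_0v-\KK_0(t\partial_t)^jv\prec t^{\alpha-1}.
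\end{equation}
\end{lemma}

\begin{proof}
Both $\kappa(t,s)$ and $|\kappa(t,s)|$ have integral $\log(t/R^2)+O(1)=\sigma/2+O(1)$ over $t<s<2t$. On this interval the weight of the norm varies by a factor $1+O((s-t)/t)$.

For $s\ge2t$ the kernel of $\KK$ is a Taylor remainder of size $t^{\lfloor\alpha\rfloor}s^{-\lfloor\alpha\rfloor-1}$. Since $\lfloor\alpha\rfloor>\alpha-1$, it contributes to $C$.

For $s\le2t$ we use $\partial_t^j\kappa(0,s)=j!\,s^{-j-1}(1+O(\sqrt s))$. The terms with $j<\alpha-1$ contribute to $C$. The term $j=\alpha-1$, if present, gives
\[
t^{\alpha-1}\int_0^{2t}\frac{\sigma(s)^{-q}}s\dd s=t^{\alpha-1}\sigma^{-q}\Big(\frac\sigma{q-1}+O(1)\Big).
\]
This proves \eqref{K1}. Keeping the signs and using $1/(\gamma_1-1)=2n-1$ gives \eqref{K2}.

The kernel of $\KK-\KK_0$ is smooth in $t$, and its derivatives $(t\partial_t)^j$ satisfy the bounds just used. Finally, substitute $s=ty$ in $\KK_0$. All derivatives $(t\partial_t)^j$ of $t\kappa(t,ty)$ are $O((y-1+\sqrt t)^{-1})$ for $1\le y\le2$, which gives \eqref{K3}.
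\end{proof}

\begin{lemma}\label{dipole}
Let $b\in S(t^\alpha)$ be a function on $(0,T]$ with $\|\dot b\|<\infty$. There is an odd $F_b\in S(\rho^{2\alpha-2}\rt)$ such that
\begin{gather}
(i\partial_t+\Delta)\Big(\frac{\chi_*b}z+F_b\Big)=\frac{i\dot b\,\chi(4r/R)}z\qquad(z\ne0),\label{dip1}\\
-4\int\frac{\partial\chi_R\,\db F_b}{\bar z}\dd x-i\big(C_\chi\dot b+\pi\KK\dot b\big)\prec t^{\alpha-1/2},\label{dip2}
\end{gather}
where the constant $C_\chi$ depends only on $\chi$.
\end{lemma}

\begin{proof}
Let $\tilde b=\theta b$ and
\[
G=(i\partial_t+\Delta)\big((1-\chi_*)\tilde b/z\big)-i\Psi\,\partial_t\tilde b.
\]
This function is supported in $R/4\le r\le2\sqrt t$ and satisfies the hypotheses of Lemma~\ref{free}. The resulting $F$ satisfies \eqref{dip1} near the origin. By uniqueness for the free equation,
\[
F^\sharp=(1-\chi_*)\frac{\tilde b}z+\int_t^\infty\partial_s\tilde b(s)\,e^{i(t-s)\Delta}\Psi(s)\dd s.
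\]
Hence $4\db F(t,0)-i\KK\dot b$ is smooth up to $t=0$. It is also $\prec t^{\alpha-1}$, so its Taylor series contains only powers $t^j$ with $j\ge\alpha-1$.

For such $j$, the polynomial solution $e^{it\Delta}(\bar zr^{2j})$ belongs to $S(\rho^{2\alpha-2}\rt)$, and its $\db$ derivative at $z=0$ is a nonzero multiple of $t^j$. Subtracting finitely many of these from $F$, we obtain $F_b$ with $4\db F_b(t,0)-i\KK\dot b=O(t^\alpha)$.

Since $\partial(1/\bar z)=\pi\delta_0$, the first term in \eqref{dip2} equals
\[
4\pi\db F_b(t,0)+\int\chi_R\frac{\Delta F_b}{\bar z}\dd x.
\]
For $r\le2R$ we have $\Delta F_b=-i\dot b\Psi-i\partial_tF_b$. The first part gives $iC_\chi\dot b$, and the second gives a term $\prec t^{\alpha-2}R^2=t^{\alpha-1/2}$.
\end{proof}

\section{Improvement of the error}\label{s4}

We prove Proposition~\ref{iter} in two steps, and then iterate it.

\subsection{The choice of the scales}\label{scales}

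Let $b\in S(t^\alpha)$ be $\CC^m$-valued, with $\|\dot b\|<\infty$, and put
\[
\tilde U=U+W,\qquad W=\chi_*(H_{a+b}-H_a)+z^mF_{b_1}e_0.
\]
The assumption on $q$ gives $|b|+t|\dot b|\lesssim\sigma^{-1/2}\lambda_m$. So $\tilde U$ is admissible, with parameters $a+b$. By \eqref{mono}, $W$ satisfies the hypotheses of Lemma~\ref{pert}. For $r\ge R/4$,
\[
z^{-m}W^1=\chi_*b_1/z+F_{b_1}+\chi_*w',
\]
where $w'\in S(t^\alpha\ell_1r^{-2})$ is holomorphic in $z$. By Lemma~\ref{pert}(i),(ii) and \eqref{dip1}, $\tilde U$ satisfies the first two conditions in \eqref{hyp}.

We compare the moments of $U$ and $\tilde U$ through \eqref{Pi}, using the factor $\bar p_k^2$ of $a$ for both. For $r\le2R$, \eqref{A2} and the mean value theorem give
\begin{equation}\label{double}
\Theta(\tilde U)-\Theta(U)-\Theta(H_{a+b})+\Theta(H_a)\prec\Lambda^{-2}t^{\alpha-1}\Big(\frac{(r+\ell_1)t^{n-1}}{\rt}+\frac{\rt}t\Big).
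\end{equation}
The difference of the middle terms in \eqref{Pi} is $\prec\Lambda^{-2}t^{\alpha-2}\rt$. Integrated against $|p_k|^2r^{k'}\prec\Lambda^2/\rt$, both errors are $\prec t^{\alpha-1/2}$.

For the last term in \eqref{Pi} we use Lemma~\ref{pert}(ii). If $k\ge2$, it carries the factor $|p_k|^2R^{2-2k}\prec\ell_1^2/R^2$ and is negligible. If $k=1$, it is given by \eqref{dip2}. Therefore
\begin{equation}\label{newPi}
\Pi_k(\tilde U)-\Pi_k(U)-i\bar p_k^2\big(\GG_k(a+b)-\GG_k(a)\big)-i\delta_{k1}\big(C_\chi\dot b_1+\pi\KK\dot b_1\big)\prec t^{\alpha-1/2}.
\end{equation}

We now choose $b=\int_0^tv$ so that
\begin{equation}\label{mod}
\bar p_k^2\big(\GG_k(a+b)-\GG_k(a)\big)+\delta_{k1}\big(C_\chi v_1+\pi\KK v_1\big)=i\Pi_k(U),\qquad1\le k\le m.
\end{equation}
We work with continuous $v$ in a fixed ball of the norm $\|\cdot\|$, taking the maximum over components. For small $T$ we have $|\dot a_j|+|v_j|\lesssim\mu_j/t$. So by \eqref{gram1}, equation \eqref{mod} has the form
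\[
2\pi\iota_kL_kv_k+\pi\delta_{k1}\KK v_1=i\Pi_k(U)+\mathcal R_k(v),
\]
where $\mathcal R(0)=0$ and $\|\mathcal R(v)-\mathcal R(\tilde v)\|\lesssim\|v-\tilde v\|$. By \eqref{A1},
\begin{equation}\label{L}
2L_1=(2n-\tfrac32)\sigma+O(\log\sigma),\qquad L_k=n\sigma+O(\log\sigma)\quad(k\ge2).
\end{equation}
Divide the $k$th equation by $2\pi\iota_kL_k$. The source then has bounded norm, by \eqref{hyp}. Since $n,q\ge2$, \eqref{K1} shows that the remaining terms have Lipschitz constant at most $\frac35+o(1)$ as $T\to0$. The contraction principle gives a solution with $\|v\|<\infty$.

It remains to check that $v\in S(t^{\alpha-1})$. The operator $\KK$ gains one derivative on $(0,T]$, so $v$ is smooth there. Suppose that $(t\partial_t)^iv\prec t^{\alpha-1}$ for $i<j$, and let $y=(t\partial_t)^jv$. Differentiating \eqref{mod} and using Lemmas~\ref{gram} and~\ref{K}, we get
\[
\big|2\pi\iota_kL_ky_k+\pi\delta_{k1}\KK_0y_1\big|\le C|y|+C_{j,\varepsilon}t^{\alpha-1-\varepsilon},
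\]
with $C$ independent of $j$. The value $\KK_0y(t)$ involves only times in $[t,2t]$. For weights $t^{\alpha-1-\varepsilon}$ with $0<\varepsilon\le1$, the operator $\KK_0$ costs at most a factor $\sigma/2+C$. We may thus take the supremum of $t^{1-\alpha+\varepsilon}|y|$ over $[t_0,T]$, absorb these terms, and let $t_0\to0$. Hence $y\prec t^{\alpha-1}$.

With this $b$, \eqref{newPi} and (S1) give $\Pi_k(\tilde U)\in S(t^{\alpha-1/2})$. Changing $\bar p_k^2$ to its value at $a+b$ does not affect this.

\subsection{The correction in the core}

We now write $U$ for $\tilde U$. The term $(1-\chi_R)N(U)$ already belongs to $\EE_{\alpha+1/4}$. The odd function $J=\frac14\chi_R|U|^{-4}N(U)$ has moments
\[
\int\bar z^{k'}J\dd x=\frac{\Pi_k(U)}{4\bar p_k^2}.
\]
Choose $\beta_k\in C_c^\infty((1,2))$ with $\int r^{2k'}\beta_k(r)\dd x=1$, and put
\[
J'=J-\sum_{k=1}^m\frac{\Pi_k(U)}{4\bar p_k^2}\,\frac{z^{k'}\beta_k(r/\ell_k)}{\ell_k^{2k'+2}}.
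\]
On $r\simeq\ell_k$ we have $\Lambda^2\prec|p_k|^2\ell_k^{k'+1}$. Hence $|U|^4(J-J')\in\EE_{\alpha+1/2}$. Moreover, $J'\in S(\Lambda^{-2}t^{\alpha-1}\rt^{-1})$ is supported in $r\le2R$. By angular orthogonality and parity,
\begin{equation}\label{moments}
\int\bar z^lJ'\dd x=0\qquad\text{for }0\le l\le2m-1.
\end{equation}

We use the following property of the weight. If $d$ is the number of $j\in\{1,\dots,m\}$ with $\ell_j\le r$, then
\begin{equation}\label{convex}
\Lambda(\varrho)\gtrsim(\varrho/r)^d\Lambda(r)\qquad\text{for all }\varrho>0.
\end{equation}
Let $g=-J'*(\pi\bar z)^{-1}$, so that $\partial g=-J'$. By \eqref{moments}, with $d$ as in \eqref{convex},
\[
g(z)=-\frac1\pi\int\Big(\frac{\bar\zeta}{\bar z}\Big)^{2d}\frac{J'(\zeta)}{\bar z-\bar\zeta}\dd\zeta .
\]
Thus, for $r\le4\sqrt t$,
\[
g\prec\Lambda^{-2}t^{\alpha-1}\int_{|\zeta|\le2R}\frac{\mathrm d\zeta}{(|\zeta|+\ell_m)|z-\zeta|}\prec\Lambda^{-2}t^{\alpha-1}\frac R{r+R}.
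\]
Time derivatives of $J'$ also satisfy \eqref{moments}, and spatial derivatives of $g$ are controlled by interior estimates on discs of radius $\rt/4$. So $g$ belongs to the corresponding symbol class.

Next put
\[
B=\chi\Big(\frac r{2\sqrt t}\Big)\,|U|^2g\;(\bar U^2,-\bar U^1)\in S\Big(\Lambda t^{\alpha-1}\frac R{r+R}\Big),
\]
where $\bar U^1,\bar U^2$ are the conjugate components of $U$. Then $U\wedge B=|U|^4g$ for $r\le2\sqrt t$. Using the cutoffs $\chi(r/\ell_j)$, split $B=\sum_{j=0}^mB_j$, with $B_m$ supported in $r\le2\ell_m$ and $B_j$ in $\ell_{j+1}\le r\le2\ell_j$ for $j<m$. Define
\[
W_0(z)=\frac1\pi\int\frac{B_m(\zeta)}{z-\zeta}\dd\zeta+\frac1\pi\sum_{j<m}\int\Big(\frac z\zeta\Big)^{m-j+1}\frac{B_j(\zeta)}{z-\zeta}\dd\zeta .
\]
Each kernel differs from the Cauchy kernel by a polynomial in $z$, so $\db W_0=B$. Also, $W_0$ has the parity of $U$. By \eqref{convex}, we have $|z/\zeta|^{m-j}\Lambda(|\zeta|)\lesssim\Lambda(r)$ on the support of $B_j$. Consequently,
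\[
W_0\prec\Lambda t^{\alpha-1}\Big(\ell_m+\int_{\ell_m\le|\zeta|\le4\sqrt t}\frac{rR\dd\zeta}{|\zeta|(|\zeta|+R)|z-\zeta|}\Big)\prec\Lambda t^{\alpha-1}\min(\rt,R).
\]
Derivatives are treated as for $g$.

Let $U'=U+\chi_*W_0$. By Lemma~\ref{pert}(iii), modulo $\EE_{\alpha+1/4}$,
\[
N(U')-N(U)=4|U|^4\partial\big(\chi_*g+|U|^{-4}\,\db\chi_*\,U\wedge W_0\big).
\]
The terms with a derivative on $\chi_*$ are supported in $r\simeq\sqrt t$ and gain the factor $R/\sqrt t=t^{1/4}$. What remains is $-4|U|^4J'$, which cancels $\chi_RN(U)$ modulo $\EE_{\alpha+1/2}$. This proves Proposition~\ref{iter}. \qed

\subsection{Conclusion}

\begin{corollary}\label{formal}
If there is an admissible $U$ of height $m$ satisfying the hypotheses of Proposition~\ref{iter} with $\alpha=nm$, then there is a formal tower of height $m$.
\end{corollary}

\begin{proof}
Proposition~\ref{iter} gives an error in $\EE_{\alpha+1/4}$. After applying Corollary~\ref{outer} at that order, \eqref{hyp} holds with $\alpha+\frac18$ in place of $\alpha$ and with $q=2$. We repeat this indefinitely, and sum the corrections to $a$ and to $V$ by (S2). The result is admissible. Comparing it with each partial sum by Lemma~\ref{pert}(i), we see that its error lies in every $\EE_\alpha$. Since $\rt\gtrsim\rho^{2nm}$, the error is flat.
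\end{proof}

\section{Construction of formal towers}\label{s5}

\subsection{The force at the center}

\begin{lemma}\label{force}
Let $U$ be a formal tower of height $m\ge1$, and let $f=f(U)$. Then
\begin{equation}\label{force1}
4\bar p_{m+1}^2f(t,0)+i\iota_m\frac{\bar a_m}{\bar a_{m-1}}\dot a_m\prec t^{n(m+1)-1/2}.
\end{equation}
In particular, $\db U(t,0)\prec\Lambda(0)\,t^{n(m+1)-1}$.
\end{lemma}

\begin{proof}
Let $X=t^{n(m+1)-1}$, which is the size of the second term in \eqref{force1} up to logarithms. Integrating \eqref{id} against $\chi_R/\bar z$ gives, up to a flat term,
\begin{equation}\label{center}
4\pi f(t,0)=\int\frac1{\bar z}\Big(i\chi_R\Theta(U)+8\chi_Rf\frac{\langle U,\db U\rangle}{|U|^2}-4f\,\partial\chi_R\Big)\dd x.
\end{equation}
We multiply by $\bar p_{m+1}^2$ and use $|p_{m+1}|^2\Lambda^{-2}\prec\ell_m^2/\rt^2$. The last term is $\prec t^{n-1}\ell_m^2/R^2\le Xt^{1/2}$. The middle term is $\prec\ell_m^2\ell_1t^{-2}\le Xt$, since $\nu^2\lesssim\rt\ell_1$ for $r\le2R$. By \eqref{A2}, replacing $\Theta(U)$ by $\Theta(H_a)$ makes an error
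\[
\prec t^{n-2}\int_0^{2R}\frac{\ell_m^2(r+\ell_1)}{\rt^2}\dd r\prec Xt.
\]

Write $y=a_{m-1}$ and $b=a_m$. Consider the last three monomials,
\[
H'=h_{m-1}+h_m+h_{m+1}=p_{m-1}\big((z^2+yb)e_{m+1}+yze_m\big).
\]
If $m=1$, then $H'=H_a$. If $m\ge2$, then $|H'|\lesssim|H_a|$, and by \eqref{mono} both $H_a-H'$ and $t\partial_t(H_a-H')$ are $\prec|H_a|\,r^2/((r+\ell_{m-1})\ell_{m-2})$. So replacing $H_a$ by $H'$ makes an error
\[
\prec\frac1t\int_0^\infty\frac{\ell_m^2\ell_{m-1}^2}{(r+\ell_{m-1})^3\ell_{m-2}}\dd r\simeq Xt^n.
\]

A direct computation gives
\[
\bar p_{m+1}^2\Theta(H')=\iota_m\,\overline{yb}^{\,2}\,\frac{y^2\dot b\,z-\dot y\,z^3}{\big(A+2\operatorname{Re}(z^2\,\overline{yb})\big)^2},\qquad A=r^4+|y|^2(r^2+|b|^2).
\]
Since $r^2|yb|\le|b/y|A$, the reciprocal of the denominator is
\[
A^{-2}-2A^{-3}\big(z^2\,\overline{yb}+\bar z^2yb\big)+O(|b/y|^2A^{-2}).
\]
The last term contributes $\prec Xt^n$ to \eqref{center}. After division by $\bar z$ and integration in the angle, only the product of $y^2\dot bz$ and $-2A^{-3}\bar z^2yb$ survives among the others. Moreover,
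\[
\int\chi_R\frac{r^2}{A^3}\dd x=\frac\pi{2|y|^6|b|^2}\big(1+O(t)\big).
\]
Hence $4\pi\bar p_{m+1}^2f(t,0)=-i\pi\iota_m\dot b\,\bar b/\bar y$ up to an error $\prec Xt^{1/2}$. This is \eqref{force1}.

By parity, $\db U(t,0)$ is orthogonal to $U(t,0)$. So $|\db U(t,0)|=|f(t,0)|\,|U(t,0)|^3$, which gives the last assertion.
\end{proof}

\subsection{Adding a bubble}

\begin{proposition}\label{exist}
For every $m\ge1$ there is a formal tower of height $m$.
\end{proposition}

\begin{proof}
We argue by induction. Let $U_{\rm o}=(z,1)$ if $m=1$. If $m\ge2$, let $U_{\rm o}$ be a formal tower of height $m-1$, with parameters $a_1,\dots,a_{m-1}$. Define
\[
a_m(t)=nmc_m\int_0^t\frac{\lambda_m(s)}s\dd s,\qquad U^0=zU_{\rm o},
\]
\[
U=\begin{cases}U^0+(\chi_*a_1+zF_{a_1})e_0,&m=1,\\ U^0+\chi_*p_{m+1}e_{m+1},&m\ge2.\end{cases}
\]
Here $F_{a_1}$ is given by Lemma~\ref{dipole} with $\alpha=n$ and $q=\gamma_1$. By Corollary~\ref{formal}, it suffices to verify that $U$ is admissible and satisfies \eqref{hyp} with $\alpha=nm$ and $q=\max(2,\gamma_m+\frac12)$.

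\smallskip\noindent\emph{Admissibility.}
Only the bound for $\db V=z\db V_{\rm o}$ in the region $r\le\ell_{m-1}$, for $m\ge2$, needs proof. There Lemma~\ref{force} and the mean value theorem give $\db V_{\rm o}\prec\Lambda_{\rm o}(\ell_m+r)/t$, where $\Lambda_{\rm o}$ is the weight of height $m-1$. With (S1), this yields \eqref{A2}.

\smallskip\noindent\emph{The error.}
Every admissible $U$ has $N(U)\in S(\Lambda^2\rho^{-2})$, which is the bound of $\EE_{nm}$ for $r\le2\ell_m$. For $r\ge\ell_m$, the function $U^0$ satisfies \eqref{basic}, and $N(U^0)=z^2N(U_{\rm o})$ is flat. So Lemma~\ref{pert}(i) gives $N(U)\in\EE_{nm}$.

The gain for $r\ge R/2$ follows from Lemma~\ref{pert}(ii). If $m=1$ we use \eqref{dip1}. If $m\ge2$ we use $p_{m+1}z^{-m}\prec\ell_m\ell_1r^{-2}$.

\smallskip\noindent\emph{The moments.}
Let $f_{\rm o}=f(U_{\rm o})$, so that $f(U^0)=\bar z^{-2}f_{\rm o}$. Integrate \eqref{id} for $U_{\rm o}$ against $\chi_R\bar z^{k'-2}$. It follows that the right side of \eqref{Pi}, evaluated at $U^0$, equals $4\pi\delta_{km}\bar p_m^2f_{\rm o}(t,0)$ up to a flat term. We subtract this identity from \eqref{Pi} for $U$.

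In the region $r\ge\ell_m$, the estimates of Section~\ref{scales} apply, with $a^0=(a_1,\dots,a_{m-1},0)$ and $a$ in place of $a$ and $a+b$. In the disc $r\le\ell_m$ we bound $\Theta(U)-\Theta(H_a)$, $\Theta(U^0)-\Theta(H_{a^0})$, and the middle terms of \eqref{Pi} separately. After multiplication by $|p_k|^2r^{k'}$, each is $\prec t^{2n-2}/r$. So the disc contributes $\prec t^{2n-2}\ell_m$. Therefore, up to $O(t^{nm-3/4})$,
\begin{equation}\label{attach}
\Pi_k(U)=i\bar p_k^2\big(\GG_k(a)-\GG_k(a^0)\big)+\begin{cases}i(C_\chi\dot a_1+\pi\KK\dot a_1),&m=1,\\ 4\pi\delta_{km}\bar p_m^2f_{\rm o}(t,0),&m\ge2.\end{cases}
\end{equation}
Apply \eqref{gram1}, integrating its second estimate along the segment from $a^0$ to $a$. The first term in \eqref{attach} becomes $2\pi i\iota_m\delta_{km}L_m\dot a_m+O(\lambda_m/t)$.

If $m=1$, then \eqref{L} and \eqref{K2} show that the terms of size $\sigma\dot a_1$ cancel. Thus $|\Pi_1|\lesssim t^{n-1}\sigma^{-\gamma_1}\log\sigma\lesssim t^{n-1}\sigma^{-1}$, as required for $q=2$.

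If $m\ge2$, then \eqref{L} and Lemma~\ref{force} give
\[
\Pi_k(U)=i\pi\iota_m\delta_{km}\Big(2n\sigma\dot a_m+\frac{\bar a_{m-1}}{\bar a_{m-2}}\dot a_{m-1}\Big)+O\Big(\frac{\lambda_m\log\sigma}t\Big).
\]
The constants \eqref{rates} satisfy
\[
\gamma_m=2\gamma_{m-1}-\gamma_{m-2}+1,\qquad 2nm\,c_mc_{m-2}=-(m-1)c_{m-1}^2.
\]
By \eqref{A1}, the two terms in the bracket cancel up to $O(\sigma^{1/2}\lambda_m/t)$. This is the required bound for $q=\gamma_m+\frac12$.
\end{proof}

\subsection{The Hopf differential}

The next estimate has no logarithmic loss, which is essential for Appendix~\ref{app}.

\begin{lemma}\label{hopf}
Let $U$ be a formal tower and $u=[U]$. Near the origin,
\[
|\nabla u|\lesssim D,\qquad |\partial u\cdot\partial u|\lesssim1/t.
\]
\end{lemma}

\begin{proof}
For $r\ge\sqrt t$, Definition~\ref{adm} gives $|\nabla u|\lesssim1$, which implies both bounds.

Let $r\le\sqrt t$. By \eqref{A2}, the contribution of $V$ to $\nabla u$ is $\prec(r+\ell_1)t^{n-1}/\rt$. This is $\prec tD$, because $D\gtrsim1$ and $1/(\rt D)\prec t^{-n/2}$ for $r\le\ell_1$. So \eqref{hopfid} and \eqref{D} give the first bound, and also $\partial u\cdot\partial u\prec D\nu/t$.

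Consider the regions
\[
\Omega_j=\{t^{1/4}\ell_j\le r\le t^{-1/4}\ell_j\}\quad(1\le j<m),\qquad \Omega_m=\{r\le t^{-1/4}\ell_m\}.
\]
Outside them $D\nu\prec t^{1/4}$, and the second bound follows.

On $\Omega_j$ put $\tilde U=U/(p_jz^{m-j})$ and $\tilde f=f(\tilde U)$. There $|\tilde U|\simeq r+\mu_j$ and $D\simeq\mu_j(r+\mu_j)^{-2}$, so $|\tilde U\wedge\partial\tilde U|\lesssim\mu_j$. By \eqref{A1} and \eqref{A2}, we have $|\partial_tU|\lesssim|U|/t$ without loss. Hence \eqref{id} gives
\[
|\partial\tilde f|\lesssim t^{-1}(r+\mu_j)^{-2}.
\]
The convolution of $1_{\Omega_j}\partial\tilde f$ with $(\pi\bar z)^{-1}$ is therefore $O(1/(t\mu_j))$, and it differs from $\tilde f$ by an antiholomorphic function on $\Omega_j$. On $\partial\Omega_j$,
\[
\tilde f\prec\frac{\rt}{t(r+\mu_j)^2}\prec\frac{t^{1/4}}{t\mu_j}.
\]
The maximum principle gives $|\tilde f|\lesssim1/(t\mu_j)$ on $\Omega_j$, and \eqref{hopfid} completes the proof.
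\end{proof}

\section{Proofs of the main results}\label{s6}

\subsection{A global approximate solution}

For each $i$, let $U_i$ be a formal tower of height $|m_i|$. Choose $O_i\in SO(3)$ mapping the north pole to $\phi_*(x_i)$, and put $u_i(t,x)=O_i[U_i(t,z_i)]$. Equation \eqref{SM} is invariant under rotations of the target and isometries of the plane. So the defect of $u_i$ is flat at $(0,x_i)$. The derivatives of $u_i$ grow at most like powers of the inverse parabolic distance to $(0,x_i)$. The map $u_i(0)$ is Lipschitz near $x_i$, where it takes the value $\phi_*(x_i)$.

For small $\epsilon_1$, let $\chi_i=\chi(|x-x_i|/\epsilon_1)$. For small $t\ge0$, let $\tilde u$ be the projection to $\Sp$ of
\[
\sum_i\chi_iu_i+\Big(1-\sum_i\chi_i\Big)\phi_*.
\]
Then $\phi_0=\tilde u(0)$ equals $\phi_*$ outside the discs $B(x_i,2\epsilon_1)$, and $\|\phi_0-\phi_*\|_{H^1\cap L^\infty}\lesssim\epsilon_1$.

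Away from the $x_i$, define the Taylor coefficients of the formal solution with data $\phi_0$ by
\[
v_0=\phi_0,\qquad v_{k+1}=\sum_{j=0}^k\binom kjv_j\times\Delta v_{k-j}.
\]
The formal series $\sum v_kt^k/k!$ has length one. By induction on $k$ and flatness of the defects, $v_k-\partial_t^k\tilde u(0)$ vanishes to infinite order at each $x_i$ and belongs to $H^\infty$. Borel's lemma gives $\zeta\in C^\infty([0,1];H^\infty)$ with
\[
\partial_t^k\zeta(0)=v_k-\partial_t^k\tilde u(0)\qquad\text{for all }k.
\]
In particular, $\zeta$ is flat at each $(0,x_i)$.

For small $t$ let $u=(\tilde u+\zeta)/|\tilde u+\zeta|$. Then $u-u_i$ is flat at $(0,x_i)$, and $\partial_t^ku(0)=v_k$ away from the $x_i$. Hence the defect of $u$ is smooth up to $t=0$, including at the $x_i$, and vanishes there to infinite order. Together with Lemma~\ref{hopf}, this gives, for all $k,s,l$,
\begin{equation}\label{approx}
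\begin{gathered}
\|\partial_t^k(u-Q)\|_{H^s}\lesssim t^{-C_{k,s}},\qquad \|\partial_tu-u\times\Delta u\|_{H^s}\lesssim t^l,\\
\|\partial u\cdot\partial u\|_{L^\infty}\le C_0/t.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

By Proposition~\ref{exact} below, there is a solution $\phi$ on some $(0,T]$ with $\|\phi-u\|_{H^s}\lesssim t^l$ for all $s,l$. By the equation, the time derivatives of $\phi-u$ obey the same bounds. This proves (i), and it suffices to prove the other assertions for $u$.

Away from the $x_i$, we have $u(t)-\phi_0\to0$ in $H^1$. Near $x_i$ we may replace $u$ by $[U]$, where $U$ is a formal tower of height $m=|m_i|$. By \eqref{mono}, \eqref{A1}, and \eqref{A2}, for $1\le j\le m$,
\[
[U](t,\lambda_jy)\longrightarrow[ye_j+c_je_{j+1}]=\BB_j(y)\qquad\text{in }C^1_{\rm loc}(\CC\setminus\{0\}).
\]
Cut a neighborhood of the origin at the radii $\sqrt{\lambda_j\lambda_{j+1}}$, $0\le j<m$. On the piece containing $r=\lambda_j$, Lemma~\ref{hopf} gives $|\nabla[U]|\lesssim\lambda_j(r+\lambda_j)^{-2}$. On the outer piece it gives $|\nabla[U]|\lesssim1$. On each piece, the energy of the profiles belonging to the other pieces tends to zero. Dominated convergence at each scale now proves \eqref{tower}.

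The same argument applied to the densities of $E$ and $\deg$ gives the two identities in (iii), since $\deg\phi_0=\deg\phi_*$. Finally, $\sup|\nabla[U]|\simeq\lambda_m^{-1}$ by Lemma~\ref{hopf} and the convergence at scale $\lambda_m$. \qed

\subsection{Proof of Corollary~\ref{cor}}

Apply Theorem~\ref{main} with the constant map $\phi_*=-Q$, one point, and $m_1=-d$. Then $-\phi(T-t)$, $0\le t<T$, is the required solution. \qed

\appendix
\section{Energy estimates near an almost conformal map}\label{app}

We use the classical local theory \cite{SSB,DW,McG} in the following form. Data in $Q+H^\infty$ give a unique solution with $\phi-Q\in C([0,T];H^\infty)$, where $T>0$ depends only on one fixed Sobolev norm of the data minus $Q$.

\begin{proposition}\label{exact}
Let $u:(0,T_0]\times\RR^2\to\Sp$ satisfy \eqref{approx}. There are $T>0$ and a solution of \eqref{SM}, with $\phi-Q\in C((0,T];H^\infty)$, such that $\|\phi-u\|_{H^s}\lesssim_{s,l}t^l$ for all $s,l$.
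\end{proposition}

\begin{proof}
For small $t_*>0$, let $\phi$ be the solution with $\phi(t_*)=u(t_*)$. We estimate it for $t\ge t_*$, with constants independent of $t_*$. While $\phi$ is close to $u$, write
\[
\phi=\frac{(1-|\eta|^2)u+2\eta}{1+|\eta|^2},\qquad\eta\perp u.
\]
We regard $u^*T\Sp$ as a complex line bundle, with $i=u\times$ and covariant derivatives $D_t,D_1,D_2$. In a local oriented orthonormal frame, $\eta$ and $\psi_\mu=\partial_\mu u$ are complex functions.

\smallskip\noindent\emph{The equation for $\eta$.}
The infinitesimal rotation that moves $u$ with velocity $\psi_\mu$ acts on the stereographic coordinate as $\frac12(\psi_\mu+\bar\psi_\mu\eta^2)$. Hence $\partial_\mu\phi$ is represented by
\[
q_\mu=D_\mu\eta+\tfrac12(\psi_\mu+\bar\psi_\mu\eta^2).
\]
With summation over $k=1,2$, equation \eqref{SM} becomes
\[
iq_t+D_kq_k+\bar\psi_k\eta q_k-\frac{2\bar\eta\,q_kq_k}{1+|\eta|^2}=0.
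\]
Expanding, we obtain
\begin{equation}\label{eta}
iD_t\eta+D_kD_k\eta+\tfrac12|\psi|^2\eta-\tfrac12\psi_k\psi_k\bar\eta+G=-\tfrac i2(\partial_tu-u\times\Delta u),
\end{equation}
where $|\psi|^2=|\psi_1|^2+|\psi_2|^2$. Every term of $G$ is at least quadratic in $(\eta,D\eta)$ and contains an undifferentiated factor $\eta$ or $\bar\eta$. Moreover, $G$ is a polynomial in the $D_k\eta$, without conjugates, and
\[
b_k:=\frac{\partial G}{\partial(D_k\eta)}=2\bar\psi_k\eta-\frac{4\bar\eta q_k}{1+|\eta|^2}.
\]
The weight $\omega=(1+|\eta|^2)^{-2}$ satisfies $\partial_k\omega=\omega\operatorname{Re}b_k$. Finally, $|\psi_k\psi_k|=4|\partial u\cdot\partial u|\le4C_0/t$.

\smallskip\noindent\emph{The energy estimates.}
Let $\xi_j=(D_kD_k)^j\eta$ and $X_j=\|\omega^{1/2}\xi_j\|_{L^2}$. Assume for now that $\|\eta\|_{W^{2,\infty}}\le1$. We write $O(t^\infty)$ for a quantity that is $O(t^l)$ for every $l$. Since the term $\frac12|\psi|^2\eta$ is symmetric, \eqref{eta} gives
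\begin{equation}\label{X0}
\frac{\mathrm d}{\mathrm dt}\|\eta\|_{L^2}\le\Big(\frac{2C_0}t+t^{-C}\|\eta\|_{W^{1,\infty}}\Big)\|\eta\|_{L^2}+O(t^\infty).
\end{equation}
For $j\ge2$, commuting \eqref{eta} with $(D_kD_k)^j$ gives
\[
iD_t\xi_j+D_kD_k\xi_j+b_kD_k\xi_j+\tfrac12|\psi|^2\xi_j-\tfrac12\psi_k\psi_k\bar\xi_j=\mathcal R_j.
\]
The commutators with $D_t$, with $|\psi|^2$, and with $\psi_k\psi_k$ have order $2j-1$. By \eqref{approx} and the Moser inequalities,
\[
\|\mathcal R_j\|_{L^2}\le t^{-C_j}\big(\|\eta\|_{H^{2j-1}}+\|\eta\|_{W^{2,\infty}}\|\eta\|_{H^{2j}}\big)+O(t^\infty).
\]
The operator $D_kD_k+\operatorname{Re}b_k\,D_k=\omega^{-1}D_k\omega D_k$ is symmetric for the weight $\omega$. The term with $\operatorname{Im}b_k$ is integrated by parts, and
\[
|\partial_t\omega|+|\partial_k(\omega\operatorname{Im}b_k)|\le t^{-C}\|\eta\|_{W^{2,\infty}}.
\]
Elliptic regularity and interpolation give, for some $C_j'$,
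\[
\|\eta\|_{H^{2j}}\lesssim X_j+t^{-C_j'}\|\eta\|_{L^2},\qquad t^{-C_j}\|\eta\|_{H^{2j-1}}\le t^{-1}X_j+t^{-C_j'}\|\eta\|_{L^2}.
\]
After increasing $C_j$, we conclude that
\begin{equation}\label{Xj}
\frac{\mathrm dX_j}{\mathrm dt}\le\Big(\frac{C_j}t+t^{-C_j}\|\eta\|_{W^{2,\infty}}\Big)X_j+t^{-C_j}\|\eta\|_{L^2}+O(t^\infty).
\end{equation}

\smallskip\noindent\emph{Closing the bootstrap.}
Assume $\|\eta\|_{W^{2,\infty}}\le t^M$, where $M$ exceeds the exponents $C$ and $C_2$ in \eqref{X0} and \eqref{Xj}. We have $\eta(t_*)=0$, and $\int_{t_*}^t(t/s)^{C'}s^l\dd s\lesssim t^{l+1}$ for $l>C'$. So Gronwall's inequality gives first $\|\eta\|_{L^2}=O(t^\infty)$, and then $\|\eta\|_{H^4}=O(t^\infty)$. This improves the assumption on an interval $[t_*,T]$, with $T$ independent of $t_*$. Now \eqref{Xj} gives $X_j=O(t^\infty)$ for every $j$. In particular, the solution exists on $[t_*,T]$.

Finally, let $t_*\to0$. A subsequence converges in $C^\infty_{\rm loc}((0,T]\times\RR^2)$ to a solution satisfying the same bounds. Its continuity in every $H^s$ follows from the equation.
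\end{proof}

\begin{thebibliography}{99}

\bibitem{BIKT1} I.~Bejenaru, A.~D.~Ionescu, C.~E.~Kenig, and D.~Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. \textbf{173} (2011).

\bibitem{BIKT2} I.~Bejenaru, A.~D.~Ionescu, C.~E.~Kenig, and D.~Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. \textbf{162} (2013).

\bibitem{BPT} I.~Bejenaru, M.~Pillai, and D.~Tataru, \emph{Near soliton evolution for $2$-equivariant Schr\"odinger maps in two space dimensions}, arXiv:2408.16973.

\bibitem{BHK} J.~B.~van den Berg, J.~Hulshof, and J.~R.~King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. \textbf{63} (2003).

\bibitem{CH} P.-H.~Chung and D.~Han, \emph{Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schr\"odinger maps}, arXiv:2612.05966.

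\bibitem{DPW} J.~D\'avila, M.~del Pino, and J.~Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. \textbf{219} (2020).

\bibitem{DW} W.~Ding and Y.~Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A \textbf{44} (2001).

\bibitem{GKT} S.~Gustafson, K.~Kang, and T.-P.~Tsai, \emph{Asymptotic stability of harmonic maps under the Schr\"odinger flow}, Duke Math. J. \textbf{145} (2008).

\bibitem{GNT} S.~Gustafson, K.~Nakanishi, and T.-P.~Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\RR^2$}, Comm. Math. Phys. \textbf{300} (2010).

\bibitem{Hi} P.~Hintz, \emph{Gluing small black holes along timelike geodesics I: formal solution}, preprint (2023).

\bibitem{Ho} R.~van der Hout, \emph{On the nonexistence of finite time bubble trees in symmetric harmonic map heat flows from the disk to the $2$-sphere}, J. Differential Equations \textbf{192} (2003).

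\bibitem{JK} J.~Jendrej and J.~Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, arXiv:2501.08396.

\bibitem{JXYZ} J.~Jendrej, J.~Xu, X.~Yuan, and L.~Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.

\bibitem{K} T.~Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

\bibitem{KP} J.~Krieger and J.~M.~Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST} J.~Krieger, W.~Schlag, and D.~Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008).

\bibitem{LSZ} Z.~Li, X.~Sun, and L.~Zhao, \emph{Optimal decay and pointwise asymptotics for two dimensional Schr\"odinger maps}, arXiv:2611.37064.

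\bibitem{McG} H.~McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem{Me} F.~Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990).

\bibitem{MRR} F.~Merle, P.~Rapha\"el, and I.~Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. \textbf{193} (2013).

\bibitem{P} G.~Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. \textbf{330} (2014).

\bibitem{RS} P.~Rapha\"el and R.~Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE \textbf{7} (2014).

\bibitem{SSB} P.-L.~Sulem, C.~Sulem, and C.~Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. \textbf{107} (1986).

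\bibitem{WZZ} J.~Wei, Q.~Zhang, and Y.~Zhou, \emph{Finite-time singularity formations for the Landau--Lifshitz--Gilbert equation in dimension two}, arXiv:2210.05800.

\bibitem{W} X.~Wei, \emph{Non-scattering Schr\"odinger maps below the harmonic-map energy}, arXiv:2612.00980.

\bibitem{Y} Y.~Yin, \emph{Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

\end{thebibliography}

\end{document}
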